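\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{od}}

\title{Multifractal exponents of the Kraichnan passive scalar in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the structure functions of a passive scalar advected by Kraichnan's rough Gaussian velocity field when the space dimension $d$ is large. We work in a mixed asymptotic regime, in which the order $p$ of the moment may grow in proportion to $d$. For every roughness exponent $\xi\in(0,2)$, we show that the scaling exponents equal $(2-\xi)p/2-\xi p(p-2)/(2d+4)$ up to an error $O(p^{3/2}/d)$, uniformly for $2<p\le\alpha_0d$, and up to $o(1/d)$ for fixed $p$. The second statement proves the $1/d$ formula predicted in 1995--96 by Chertkov, Falkovich, Kolokolov and Lebedev. The first confirms the parabola of Balkovsky and Lebedev on an initial interval of values of $p/d$. We deduce the strength of the latent singularities that appear in a growing number of samples.
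\end{abstract}

\section{Introduction}

A passive scalar is a quantity, such as a dye concentration, that is carried by a flow without acting on it. In turbulent flows it is multifractal: the exponents defined by
\[
\E|\theta(x)-\theta(y)|^p\simeq|x-y|^{\zeta_p}
\]
are not linear in $p$. The reference model is due to Kraichnan \cite{K68,K94}. The velocity is Gaussian, white in time and incompressible, and its increments over a distance $r$ have variance of order $r^\xi$, with $0<\xi<2$. The model owes its status to two perturbative computations of the exponents (see the review \cite{FGV}). One is an expansion in $\xi$ \cite{GK,BGK}. The other is an expansion in the inverse of the dimension $d$, due to Chertkov, Falkovich, Kolokolov and Lebedev \cite{CFKL} for $p=4$ and to Chertkov and Falkovich \cite{CF} for even $p$. It predicts that, for every $\xi$,
\begin{equation}\label{cfkl}
\zeta_p=\frac{(2-\xi)p}{2}-\frac{\xi\,p(p-2)}{2d}+o(1/d).
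\end{equation}
The derivation is formal. It perturbs zero modes of degenerate elliptic operators, and it does not justify exchanging the expansion with the limit of small scales.

On the rigorous side, Le Jan and Raimond \cite{LJR02,LJR04} constructed the dynamics at zero diffusivity, and Hakulinen \cite{Hak} proved that the stationary correlation functions exist. Eyink \cite{Ey} obtained inequalities between exponents. Sharp regularity results for second moments are due to Galeati, Grotto and Maurelli \cite{GGM} and to Drivas, Galeati and Pappalettera \cite{DGP}. Higher moments continue to be studied numerically \cite{LCT} and, in shell models, by formal expansions \cite{MT}. We know of no proof of \eqref{cfkl}.

Two large parameters are present, and three asymptotics can be considered:
\begin{itemize}
\item $d\to\infty$ with $p$ fixed, which is the setting of \eqref{cfkl};
\item $p\to\infty$ with $d$ fixed, where only extreme events matter;
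\item $p=\alpha d\to\infty$, a mixed regime in which the two terms of \eqref{cfkl} have the same order.
\end{itemize}
In the last regime, an instanton computation of Balkovsky and Lebedev \cite{BL} predicts
\begin{equation}\label{bl}
\frac{\zeta_{\alpha d}}{d}\longrightarrow\frac{(2-\xi)\alpha}{2}-\frac{\xi\alpha^2}{2}
\end{equation}
up to $\alpha=(2-\xi)/(2\xi)$, and a constant limit beyond this value.

In this paper we prove \eqref{cfkl} for all real $p>2$, and \eqref{bl} for $\alpha\le\alpha_0(\xi)$. The regime $p=\alpha d$ resembles the mixed asymptotics of Bacry, Gloter, Hoffmann and Muzy \cite{BGHM} for random cascades. They tie the number of samples to the resolution, and determine when a partition function behaves like its mean and when it is governed by its largest term. Here we tie the number $d$ of directions of space to the order $p$. For $p\simeq d$, a moment of order $p$ detects the supremum over all directions. Our main step is to show that, even for such $p$, the sum of the squared eigenvalues of the coarse-grained Hessian of $\theta$ is not governed by its largest term. The coarse-grained gradient then behaves like a log-normal cascade. Our estimates rest on an exact balance identity.

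Section \ref{s:model} recalls the model. Section \ref{s:main} states and proves the two main theorems. Section \ref{s:link} describes the singularities seen in $r^{-\chi}$ samples at resolution $r$. Three auxiliary lemmas are proved in the Appendix.

\section{Kraichnan model: Definitions and properties}\label{s:model}

\subsection{Definition of the model}

Fix $\xi\in(0,2)$, put $\beta=\xi/2$, and let $d\ge3$. Denote by $\Pi_k$ the orthogonal projection on $k^\perp$. The velocity $W$ is the centered Gaussian field with
\[
\E\,W(t,x)\otimes W(t',y)=(t\wedge t')\int e^{ik\cdot(x-y)}\,\Pi_k\,m(dk),
\qquad m(dk)=\frac{c\,dk}{(1+|k|^2)^{(d+\xi)/2}},
\]
where $c>0$ is arbitrary. Define $\kappa$ by $\int\Pi_k\,m(dk)=\kappa I$. The forcing $\Xi$ is an independent centered Gaussian field with covariance $(t\wedge t')\Gamma(x-y)$, where $\Gamma\ne0$ is a radial, positive definite Schwartz function. At zero diffusivity, the transport equation reads in It\^o form
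\begin{equation}\label{spde}
d\theta+dW\cdot\nabla\theta=\frac\kappa2\Delta\theta\,dt+d\Xi .
\end{equation}

We call \emph{steady state} a measurable adapted solution of \eqref{spde}, tested against Schwartz functions, with two properties. The law of $\theta(t,\cdot)$ is independent of $t$ and invariant under Euclidean motions, and $\theta(t,x)$ has finite moments of all orders.

A steady state is obtained by integrating the forcing from time $-\infty$ along the flow of kernels of \cite{LJR02,LJR04}. Given $W$, the resulting $\theta(t,x)$ is Gaussian. Its variance $\mathcal V$ is the conditional mean of the time integral of $\Gamma$, evaluated at the separation of two particles. The distance between the particles has generator $\frac12r^{1-d}\partial_r(r^{d-1}b(r)\partial_r)$, with $b(r)\asymp r^\xi\wedge1$. For $d\ge3$, its Green operator maps $|\Gamma|$ to a function bounded by some $c_0$, and Khas'minskii's lemma gives $\E\mathcal V^n\le n!\,c_0^n$. Our results hold for any steady state, and we drop the time variable.

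\subsection{Scaling exponents}

Let $\delta_r\theta=\theta(re_1)-\theta(0)$, and set
\[
\zeta_p^-=\liminf_{r\to0}\frac{\log\E|\delta_r\theta|^p}{\log r},\qquad
\zeta_p^+=\limsup_{r\to0}\frac{\log\E|\delta_r\theta|^p}{\log r}.
\]
The two-point function solves a closed equation, which gives $\zeta_2^\pm=2-\xi$ \cite{K68}. Note that $r\to0$ is taken first, at fixed $d$ and $p$.

\section{Mixed asymptotics for the Kraichnan model}\label{s:main}

\subsection{Definitions and notations}

We assume $2<p\le d$ and put $\alpha=p/d$. We write $|\cdot|$ for the Euclidean norm of a tensor, $|\cdot|_\op$ for the operator norm, and $\|X\|=(\E|X|^p)^{1/p}$. A field with no argument is evaluated at the origin.

Let $P_u=e^{u\Delta/2}$ and $\theta_u=P_u\theta$. To look at the scale $s\in(0,1]$, we put
\[
\vartheta(x)=\theta(\sqrt s\,x),\qquad G_u=\nabla\vartheta_u,\qquad H_u=\nabla^2\vartheta_u,
\]
and we omit the index $u$ on $G$ and $H$ when $u=1$. Our main quantities are
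\[
\lambda(s)=\|\partial_1\theta_s\|,\qquad D(s)=-\frac{2s\lambda'(s)}{\lambda(s)},\qquad
\Lambda=\|G\|,\qquad \Lambda_*=\frac{\sqrt p}{d}\,\Lambda .
\]
By isotropy, $\Lambda$ is a constant multiple of $\sqrt s\,\lambda(s)$. A family $(g_u)$ of derivatives of $\vartheta_u$ has \emph{size} $A$ if $\|g_u\|\le Au^{-3}$ for $0<u\le1$.

Let $Z$ be a standard Gaussian vector in $\R^d$, independent of $\theta$. We write $\E_Z$ for the mean over $Z$, and $\Pi=\Pi_Z$. Derivatives of $\vartheta_1$ extend to entire functions. For such a function $g$ and for $0<v<1/2$, we denote by $g^\ev$ and $g^\od$ the real and imaginary parts of $g(i\sqrt vZ)$. For a random function $\psi$ of $Z$, the notation $\psi=O(a)$ means
\[
\big\|(\E_Z|\psi|^2)^{1/2}\big\|\le C(1-2v)^{-4}a .
\]
Constants $C$ depend only on $\xi$, unless stated otherwise, and $d$ is large. ``For small $s$'' means for $s$ below a threshold that may depend on $d$, $p$ and the steady state.

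\subsection{Scaling properties}

\begin{theo}\label{t:mixed}
{\bf Scaling exponents in the mixed regime.}
For every $\xi\in(0,2)$ there are $\alpha_0>0$, $d_0$ and $C$ such that, for $d\ge d_0$ and $2<p\le\alpha_0d$,
\[
\Big|\zeta_p^\pm-\frac{(2-\xi)p}{2}+\frac{\xi\,p(p-2)}{2(d+2)}\Big|\le C\,\frac{p^{3/2}}{d}.
\]
In particular, \eqref{bl} holds for $0<\alpha\le\alpha_0$.
\end{theo}

\begin{theo}\label{t:fixed}
{\bf Scaling exponents at fixed order.}
For every $\xi\in(0,2)$ and every real $p>2$,
\[
\lim_{d\to\infty}d\,\Big(\frac{(2-\xi)p}{2}-\zeta_p^\pm\Big)=\frac{\xi\,p(p-2)}{2}.
\]
\end{theo}

\begin{rem}
The constants do not depend on the forcing, so the limits are universal. For example, $2\zeta_2-\zeta_4^\pm\sim4\xi/d$, which is the formula of \cite{CFKL}.
\end{rem}

\begin{rem}
We do not prove the whole prediction of \cite{BL}. The values $\alpha>\alpha_0$, and in particular the plateau, are not covered. Nor do we show that $\zeta_p^-=\zeta_p^+$ at fixed $d$.
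\end{rem}

Both theorems come from estimates of $D(s)$. Section \ref{s:bal} establishes the balance identity. Section \ref{s:hess} uses it to bound the largest eigenvalue of $H$, and Section \ref{s:end} completes the proof of Theorem \ref{t:mixed}. Theorem \ref{t:fixed} needs one more cancellation, which is proved in Section \ref{s:fixed}.

\subsection{Proof of Theorem \ref{t:mixed}}

\subsubsection{A balance identity}\label{s:bal}

Coarse-grained balance equations are a classical tool (see \cite{Ey}). With a Gaussian filter they take a very explicit form.

Let $T=(T_a)$ be a finite family $T_a=\mathcal P_a(\nabla)\vartheta_1$, where $\mathcal P_a$ is a monomial of degree $n_a\in\{1,2\}$. Let $\Phi$ be a $C^2$ function whose derivatives grow polynomially, and put $B=\Phi''(T)$. For an array $U$ with rows $U_a\in\R^d$, write $B[U]=\sum_{a,b}B_{ab}\,U_a\cdot U_b$. The array $U\Pi$ has rows $\Pi U_a$. Translation invariance gives
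\begin{equation}\label{ibp}
\E\,\Phi'(T)\cdot\Delta T=-\E B[\nabla T],
\end{equation}
and therefore
\begin{equation}\label{ds}
2s\frac{d}{ds}\E\Phi(T)=\E\sum_an_aT_a\,\partial_a\Phi(T)-\E B[\nabla T].
\end{equation}
Finally, let
\[
V_a(z)=\big(\mathcal P_a(\nabla+z)\nabla\vartheta_1\big)(z),
\]
where the derivatives act on $\vartheta_1$ only.

\begin{prop}\label{p:bal}
We have $\lambda(s)>0$, and
\begin{equation}\label{bal}
\E B[\nabla T]=\frac{\beta}{d-1}\int\frac{\pi_s(dv)}{v}\,
\E\,\E_Z\Big\{B[V^\od\Pi]+B[V^\ev\Pi]-B[\nabla T\,\Pi]\Big\}+R .
\end{equation}
Here $|R|\le\epsilon(s)\Lambda^2\,\E|B|_\op$, with $\epsilon(s)\to0$ as $s\to0$. The measure $\pi_s$ on $(0,1/2)$ does not depend on $T$ or $\Phi$. For small $s$ it satisfies
\begin{gather}
\Big|\int d\pi_s-1\Big|+\Big|\int(d+2)v\,d\pi_s-(1-\beta)\Big|\le d^{-2},\label{pi1}\\
\int v^j(1-2v)^{-8}\,d\pi_s\le Cd^{-j}\qquad(0\le j\le8).\label{pi2}
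\end{gather}
\end{prop}

\begin{proof}
Write $T_a=\int\vartheta\rho_a$, where $\rho_a$ is a derivative of the Gaussian density. In the variable $x/\sqrt s$, the spectral measure of the velocity is
\[
m_s(dk)=\frac{c\,s^{\beta-1}dk}{(s+|k|^2)^{(d+\xi)/2}}
=c's^{\beta-1}\int_0^\infty\mathcal N(0,yI)(dk)\,\nu_s(dy),
\]
where $\nu_s(dy)=y^{-1-\beta}e^{-s/(2y)}dy$. Since $W$ is divergence free, it contributes $\int\Pi_kJ_a\cdot\overline{J_b}\,dm_s$ to the bracket of $T_a$ and $T_b$, with
\[
J_a(k)=\int\rho_a\,e^{ik\cdot x}\,\nabla\vartheta\,dx=e^{-|k|^2/2}V_a(ik).
\]
We apply It\^o's formula to $\Phi(T)$, and use stationarity and \eqref{ibp}. This yields
\begin{multline}\label{raw}
\int\E B[\nabla T\,\Pi_k]\,dm_s\\
=\int e^{-|k|^2}\E\big\{B[\Re V(ik)\Pi_k]+B[\Im V(ik)\Pi_k]\big\}\,dm_s+\E\sum_{a,b}B_{ab}\Gamma_{ab},
\end{multline}
where $\Gamma_{ab}=\iint\rho_a(x)\rho_b(x')\Gamma(\sqrt s(x-x'))\,dx\,dx'$. As $\int\rho_a=0$, we have $|\Gamma_{ab}|\le C(d,\Gamma)s$.

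If $\lambda(s)=0$, then $\theta$ is constant in space. This contradicts \eqref{raw} for $\Phi=(\partial_1\vartheta_1)^2$, because the last term is then positive. So $\lambda>0$. As $\lambda$ is nonincreasing, $\Lambda^2/s$ is bounded below on $(0,1]$.

Next,
\[
e^{-|k|^2}\mathcal N(0,yI)(dk)=(1+2y)^{-d/2}\mathcal N(0,vI)(dk),\qquad v=\frac{y}{1+2y}.
\]
Subtract $\int e^{-|k|^2}\E B[\nabla T\Pi_k]\,dm_s$ from both sides of \eqref{raw}. The left side becomes $c's^{\beta-1}(1-1/d)I(s)\,\E B[\nabla T]$, where
\[
I(s)=\int\big(1-(1+2y)^{-d/2}\big)\nu_s(dy).
\]
Dividing by the prefactor gives \eqref{bal}, with the stated bound on $R$ and with
\[
\pi_s(dv)=\frac{d}{\beta I(s)}\,v\,(1+2y)^{-d/2}\,\nu_s(dy).
\]
An integration by parts in $I(0)$ shows that $\pi_0$ is a probability measure. Its density is proportional to $v^{-\beta}(1-2v)^{d/2+\beta-1}$. Under $\pi_0$, the variable $2v$ thus has the Beta law with parameters $1-\beta$ and $d/2+\beta$, and the mean of $(d+2)v$ is $1-\beta$. Finally, $d\pi_s/d\pi_0\to1$ boundedly as $s\to0$. This proves \eqref{pi1} and \eqref{pi2}.
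\end{proof}

By \eqref{pi2}, a nonnegative power of $v$ in an error term can be replaced by the same power of $1/d$ after integration. We do so without further comment. We also take $s$ small enough for $R$ to be absorbed in the other errors.

\subsubsection{The largest eigenvalue of the Hessian}\label{s:hess}

For $n=1$ let $f=\partial_1\vartheta_1$, and for $n=2$ let $f=\partial_1\partial_2\vartheta_1$. We write $f_u$ for the same derivative of $\vartheta_u$. When $\|f\|>0$, put
\[
D_n=(p-1)\,\frac{\E|f|^{p-2}|\nabla f|^2}{\|f\|^p}.
\]
By \eqref{ds},
\begin{equation}\label{dlog}
\frac{d\log\|f\|}{d\log s}=\frac{n-D_n}{2},
\end{equation}
and in particular $D_1=D$.

\begin{prop}\label{p:rough}
Let $s$ be small. Suppose that $\|G_u\|\le\Lambda/u$ and $\|f_u\|\le Au^{-2}$ for $0<u\le1$, and put $\varepsilon=(\sqrt\alpha A+\Lambda_*)/\|f\|$. Then
\[
|\sqrt{D_1}-\sqrt\beta|\le C\varepsilon\quad\text{if }n=1,\qquad
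\sqrt{D_2}\le\sqrt{2\beta}+C\varepsilon\quad\text{if }n=2 .
\]
\end{prop}

\begin{proof}
We apply Proposition \ref{p:bal} with $\Phi=|f|^p$. In the two cases,
\[
V=\nabla f+z_1G,\qquad V=\nabla f+z_1He_2+z_2He_1+z_1z_2G,
\]
where all fields are evaluated at $z$.

By Lemmas \ref{l:heat} and \ref{l:iso}, $\nabla f$ has size $CA$. The fields that multiply a single coordinate of $z$ have size $C\sqrt{d/p}\,(A+\Lambda_*)$. For $n=2$ this uses
\[
d^{-1}\|\tr H_u\|=d^{-1}\|\operatorname{div}G_u\|\le C\Lambda_*u^{-3/2}.
\]
The field that multiplies $z_1z_2$ has size $\Lambda=d\Lambda_*/\sqrt p$.

Let $U=Z_1G$ if $n=1$, and $U=Z_1He_2+Z_2He_1$ if $n=2$. Lemma \ref{l:taylor} gives
\[
V^\od=\sqrt v\,\Big\{U+O\big((1+vd)\sqrt{d/p}\;\varepsilon\|f\|\big)\Big\},\qquad
V^\ev=\nabla f+O\Big(\frac{vd}{\sqrt p}\,\varepsilon\|f\|\Big).
\]
Set
\[
M=\frac{\beta(p-1)}{(d-1)\|f\|^p}\,\E|f|^{p-2}\,\E_Z|\Pi U|^2 .
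\]
We expand the squares in \eqref{bal}. The cross terms are bounded by the Cauchy--Schwarz inequality with weight $|f|^{p-2}$, and the errors by H\"older's inequality. We find
\[
\Big|D_n-M\!\int d\pi_s\Big|\le C\varepsilon\big(\sqrt{D_n}+\sqrt M\big)+C\varepsilon^2 .
\]
Note that $\varepsilon\ge\sqrt\alpha$, since $A\ge\|f\|$. It remains to estimate $M$.

For every unit vector $e$,
\begin{equation}\label{sphere}
\E_Z(Z\cdot e)^2|\Pi G|^2=|G|^2-\frac{|G|^2+2(G\cdot e)^2}{d+2}.
\end{equation}
For $n=1$, this and Lemma \ref{l:iso} give $M=\beta(d+p)/(d+2)$, which is within $C\alpha$ of $\beta$.

For $n=2$, we have $\E_Z|\Pi U|^2\le|He_1|^2+|He_2|^2$. The vector $(H_{i2})_{i\neq2}$ is isotropic in $\R^{d-1}$, and $\|H_{22}\|\le2\|f\|+C\Lambda_*$. By Lemma \ref{l:iso},
\[
M\le\frac{2\beta}{d-1}\Big(d+p-3+(p-1)\frac{\|H_{22}\|^2}{\|f\|^2}\Big)\le2\beta+C\varepsilon^2 .
\]
The proposition follows.
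\end{proof}

The next statement is the main step. It says that the top eigenvalue of $H$ is smaller than the natural size $\Lambda$ of $|H|$ by a factor $\sqrt p$.

\begin{prop}\label{p:hess}
If $\alpha_0$ is small enough and $p\le\alpha_0d$, then, for small $s$,
\begin{equation}\label{doubling}
\|G_u\|\le\Lambda/u,\qquad
\big\||H_u|_\op\big\|\le Cp^{-1/2}\Lambda\,u^{-3/2}\qquad(0<u\le1).
\end{equation}
Moreover, $\||\Delta H_u|_\op\|\le C\Lambda$ for $1/2\le u\le1$.
\end{prop}

\begin{proof}
{\bf First step: the gradient.} By Lemma \ref{l:heat}, $s\lambda(s)\to0$ as $s\to0$. Consider a small $s$ at which $s\lambda(s)$ equals its maximum over $(0,s]$. There $\|G_u\|\le\Lambda/u$, and Proposition \ref{p:rough} applies with $n=1$ and $A=\|f\|$. As $\Lambda_*\le Cd^{-1/2}\|f\|$, we obtain
\begin{equation}\label{D1}
|D(s)-\beta|\le C\sqrt\alpha .
\end{equation}
If $\alpha_0$ is small, $s\lambda(s)$ has a positive derivative at such a point. Hence it has no interior maximum on any small interval $(0,s']$, and so it is nondecreasing near $0$. This proves the first bound in \eqref{doubling}. It also proves \eqref{D1} for all small $s$.

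{\bf Second step: one entry of the Hessian.} Put $\varrho(s)=\|H_{12}\|/\Lambda_*$. By the first step and Lemma \ref{l:heat}, $\bar\varrho=\limsup_{s\to0}\varrho(s)$ is finite. Suppose that $\bar\varrho>0$.

For small $s$ we have $\varrho\le2\bar\varrho$ on $(0,s]$. By rescaling,
\begin{equation}\label{h12}
\|(H_u)_{12}\|=u^{-1}\varrho(us)\Lambda_*(us)\le2\bar\varrho\,\Lambda_*(s)\,u^{-3/2}.
\end{equation}
Wherever $\varrho(s)\ge\bar\varrho/2$, Proposition \ref{p:rough} therefore applies with $n=2$ and $\varepsilon\le4\sqrt\alpha+2/\bar\varrho$. If $\alpha_0$ and $1/\bar\varrho$ are below a constant depending only on $\xi$, then \eqref{dlog} and \eqref{D1} give, at these points,
\[
\frac{d\log\varrho}{d\log s}=\frac{1+D_1-D_2}{2}\ge\frac{1-\beta}{4}.
\]
As $s$ decreases to $0$, $\varrho$ must then reach $[0,\bar\varrho/2]$ and stay there. This contradicts the definition of $\bar\varrho$. Thus $\bar\varrho\le C$, and $\|(H_u)_{12}\|\le C\Lambda_*u^{-3/2}$ for small $s$.

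{\bf Third step: the supremum over directions.} We also have $d^{-1}\|\tr H_u\|\le C\Lambda_*u^{-3/2}$. Lemma \ref{l:iso} then bounds $\||H_u|_\op\|$ by $C(d/p)\Lambda_*u^{-3/2}$, which is the second bound in \eqref{doubling}. For $u\ge1/2$, Lemma \ref{l:heat} shows that applying $\Delta$ to $(H_u)_{12}$ or to $\tr H_u$ costs at most a factor $C\sqrt p$. Lemma \ref{l:iso} then gives the last claim.
\end{proof}

\subsubsection{End of the proof}\label{s:end}

Let $w=|G|^{p-2}$, and define
\begin{multline}\label{calE}
\mathcal E=\E_Z\Big\{|\nabla H[Z]\,\Pi|^2-\big\langle H\Pi,\nabla^2H[Z,Z]\big\rangle\\
-(1+\beta)\big(|\Pi HZ|^2-\nabla^2G[Z,Z]\cdot\Pi G\big)\Big\}.
\end{multline}
Brackets denote directional derivatives. Since $\E_Z|\nabla^2g[Z,Z]|^2=|\Delta g|^2+2|\nabla^2g|^2$, Lemma \ref{l:heat} and \eqref{doubling} give
\begin{equation}\label{zz}
\nabla^2G[Z,Z]=O(\sqrt p\,\Lambda),\qquad \nabla^2H[Z,Z]=O(\sqrt p\,\Lambda).
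\end{equation}
Hence
\begin{equation}\label{Ebound}
|\E\,w\mathcal E|\le C\sqrt p\,\Lambda^p .
\end{equation}

\begin{prop}\label{p:exp}
Let $p\le\alpha_0d$ and let $s$ be small. Suppose that $\||H_u|_\op\|\le\eta\Lambda u^{-3}$ for $0<u\le1$, where $\eta\le C$. Then
\[
\Big|D(s)-\beta\,\frac{d+p}{d+2}\Big|\le\frac Cd\Big(p\eta+\frac{p}{\sqrt d}+\frac{|\E\,w\mathcal E|}{\Lambda^p}\Big).
\]
\end{prop}

\begin{proof}
Take $T=G$ and $\Phi=|G|^p$. Then $B=pw(I+(p-2)\hat G\otimes\hat G)$, where $\hat G=G/|G|$. By \eqref{ds}, $\E B[\nabla G]=pD\Lambda^p$. Here $V=H+z\otimes G$, and for a unit vector $e$ we put $V_e=He+(z\cdot e)G$ and
\[
q(e)=\int\frac{\pi_s(dv)}{v}\,\E_Z\big\{|\Pi V_e^\od|^2+|\Pi V_e^\ev|^2-|\Pi He|^2\big\}.
\]
Up to the term $R$, identity \eqref{bal} reads
\begin{equation}\label{Dq}
D\Lambda^p=\frac{\beta}{d-1}\,\E\,w\Big\{\sum_jq(e_j)+(p-2)\,q(\hat G)\Big\}.
\end{equation}
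In what follows, errors on $q$ are measured in $L^{p/2}$.

{\bf The direction $e=\hat G$.} Lemma \ref{l:taylor} and Proposition \ref{p:hess} give
\[
V_e^\od=\sqrt v\,\big\{(Z\cdot e)G+O((\eta+v\sqrt p)\Lambda)\big\},\qquad
V_e^\ev=He+O(v\Lambda).
\]
Since $\|He\|\le\eta\Lambda$, formula \eqref{sphere} shows that
\[
q(\hat G)=\frac{d-1}{d+2}\,|G|^2
\]
up to an error $C(\eta+\sqrt p/d)\Lambda^2$.

{\bf The trace.} Both $G$ and $H$ have size $C\Lambda$. Lemma \ref{l:taylor} gives
\begin{align*}
V^\ev&=H-\tfrac v2\nabla^2H[Z,Z]-v\,Z\otimes HZ+O\big(v^2\sqrt{pd}\,\Lambda\big),\\
v^{-1/2}V^\od&=Z\otimes G+\nabla H[Z]-\tfrac v2Z\otimes\nabla^2G[Z,Z]+O\big((v\sqrt p+v^2p\sqrt d)\Lambda\big).
\end{align*}
We expand $v^{-1}(|V^\od\Pi|^2+|V^\ev\Pi|^2-|H\Pi|^2)$ and keep the terms
\begin{multline*}
|Z|^2|\Pi G|^2+|\nabla H[Z]\Pi|^2-\big\langle H\Pi,\nabla^2H[Z,Z]\big\rangle\\
+(v|Z|^2-2)\big(|\Pi HZ|^2-\nabla^2G[Z,Z]\cdot\Pi G\big).
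\end{multline*}
By \eqref{zz} and \eqref{pi2}, each discarded product contributes at most $C\sqrt{p/d}\,\Lambda^2$.

The first term kept has mean $(d-1)|G|^2$. The last factor is homogeneous of degree two in $Z$, so the factor $|Z|^2$ multiplies its mean by $d+2$. Using \eqref{pi1}, we obtain
\[
\sum_jq(e_j)=(d-1)|G|^2+\mathcal E
\]
up to an error $C\sqrt{p/d}\,\Lambda^2$.

In \eqref{Dq}, the main terms add up to $\beta\big(1+\frac{p-2}{d+2}\big)\Lambda^p$. H\"older's inequality bounds the others as claimed.
\end{proof}

The product $p(d+p)/(d+2)$ that appears here is, up to a constant, the moment Lyapunov exponent of a smooth isotropic incompressible flow (see \cite{FGV}).

We now return to the increments. As $\theta_u\to\theta$ in $L^p$, Lemma \ref{l:heat} gives
\[
\|\delta_r\theta\|\le r\lambda(r^2)+\int_0^{r^2}\|\Delta\theta_u\|\,du
\le r\lambda(r^2)+C(d,p)\int_0^{r^2}u^{-1/2}\lambda(u/2)\,du .
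\]
For the converse, note that any vector $x$ is a sum of at most $2+|x|/r$ vectors of length $r$. By isotropy,
\[
r\lambda(r^2)=\big\|\E_Z\,Z_1(\theta(rZ)-\theta(0))\big\|\le C(d)\,\|\delta_r\theta\| .
\]
Suppose that $D^-\le D(s)\le D^+<1$ for small $s$. Integrating the definition of $D$ and using these two bounds, we get
\begin{equation}\label{transfer}
p(1-D^+)\le\zeta_p^-\le\zeta_p^+\le p(1-D^-).
\end{equation}

By Proposition \ref{p:hess}, we may take $\eta=Cp^{-1/2}$ in Proposition \ref{p:exp}. Together with \eqref{Ebound}, this gives
\[
\Big|D(s)-\beta\,\frac{d+p}{d+2}\Big|\le\frac{C\sqrt p}{d}
\]
for small $s$. Since
\[
p\Big(1-\beta\,\frac{d+p}{d+2}\Big)=\frac{(2-\xi)p}{2}-\frac{\xi\,p(p-2)}{2(d+2)},
\]
Theorem \ref{t:mixed} follows from \eqref{transfer}. \qed

\subsection{Proof of Theorem \ref{t:fixed}}\label{s:fixed}

Now $p>2$ is fixed, and constants may depend on $p$. The notation $o(1)$ refers to $d\to\infty$, uniformly for small $s$. In view of Proposition \ref{p:exp} and \eqref{transfer}, it is enough to show that we can take $\eta=o(1)$, and that $\E\,w\mathcal E=o(\Lambda^p)$.

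Let $T=(G,H)$, and put
\[
F=|G|^2,\qquad N=\tr H^2,\qquad K=\tr H^4 .
\]
By Lemma \ref{l:heat} and \eqref{doubling}, $T$ and $\nabla T$ have size $C\Lambda$.

\subsubsection{The balance identity at leading order}

\begin{prop}\label{p:lead}
Let $\Phi=\varphi(F,N,K)$ be equal to $F^{p/2}$, or be $p$-homogeneous in $T$ with $\varphi$ smooth where $F+N>0$. Assume that $\varphi$ does not depend on $d$. Then, up to an error $Cd^{-1/2}\Lambda^p$,
\[
\tfrac12\E B[\nabla T]=\E\Big[\beta F\varphi_F+\big(2\beta N+\beta(1-\beta)F\big)\varphi_N+4\beta K\varphi_K\Big].
\]
\end{prop}

\begin{proof}
We have $|B|_\op\le C|T|^{p-2}$. Define two arrays by their $i$-th columns:
\[
U_i=\big(G_iZ,\;Z\otimes He_i+He_i\otimes Z\big),\qquad U'_i=\big(0,\;G_i\,Z\otimes Z\big).
\]
Then $U=O(\sqrt d\,\Lambda)$ and $U'=O(d\Lambda)$. Lemma \ref{l:taylor} gives
\[
V^\od=\sqrt v\,\{U+O((1+vd)\Lambda)\},\qquad
V^\ev=\nabla T-vU'+O\big(v\sqrt d\,(1+vd)\Lambda\big).
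\]
Removing $\Pi$ changes $U$ by $O(\Lambda)$ and $U'$ by $O(\sqrt d\,\Lambda)$. The cross term between $\nabla T$ and $U'$ is negligible, because $|\E_ZU'|=\sqrt{dF}$. Hence, up to the stated error, \eqref{bal} and \eqref{pi1} give
\[
\E B[\nabla T]=\frac\beta d\,\E\,\E_ZB[U]+\frac{\beta(1-\beta)}{d^2}\,\E\,\E_ZB[U'].
\]

We compute the right side by the chain rule. Along $U_i$, the first derivatives of $F$, $N$, $K$ are
\[
2G_i\,G\cdot Z,\qquad 4Z\cdot H^2e_i,\qquad 8Z\cdot H^4e_i .
\]
The sums over $i$ of their mean squares are bounded by constant multiples of $|T|^4$, $|T|^4$ and $|T|^8$. Along $U_i'$ the first derivatives are $0$, $2G_i\,Z\cdot HZ$ and $4G_i\,Z\cdot H^3Z$, and the same bounds hold with an extra factor $d$. The terms containing $\varphi''$ therefore contribute at most $C|T|^p/d$.

The second derivative of $K$ along a symmetric matrix $X$ is $8\tr(H^2X^2)+4\tr(HXHX)$. Summing over $i$ and averaging over $Z$, the second derivatives of $F$, $N$, $K$ along $U$ are
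\[
2dF,\qquad 4(d+1)N,\qquad 8(d+3)K+8N^2+8\tr H\,\tr H^3 .
\]
Along $U'$ they are $0$, $2d(d+2)F$, and a quantity bounded by $Cd|T|^4$. Since $|\tr H|\le\sqrt{dN}$, the proposition follows.
\end{proof}

\subsubsection{A law of large numbers for the Hessian}

By \eqref{ds} and Proposition \ref{p:lead}, $s\frac{d}{ds}\E\varphi=\E\,\mathcal X\varphi$ up to an error $Cd^{-1/2}\Lambda^p$. Here $\mathcal X$ is the vector field defined by
\[
\mathcal XF=(1-\beta)F,\qquad
\mathcal X(N-\beta F)=2(1-\beta)(N-\beta F),\qquad
\mathcal XK=4(1-\beta)K .
\]
Put
\[
Y=(N-\beta F)^2+K,\qquad \psi=(F^2+Y)^{p/4}-F^{p/2}.
\]
We have $F^2+Y\asymp|T|^4$, so the proposition applies to both terms of $\psi$. Moreover $\psi\asymp Y(F^2+Y)^{p/4-1}$. Therefore
\[
\mathcal X\psi=\tfrac p2(1-\beta)\big\{\psi+Y(F^2+Y)^{p/4-1}\big\}\ge\big(\tfrac p2(1-\beta)+c\big)\psi
\]
for some $c>0$, while $\mathcal XF^{p/2}=\frac p2(1-\beta)F^{p/2}$. The ratio $\omega(s)=\E\psi/\Lambda^p$ is bounded by $C$, and it satisfies
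\[
s\,\omega'(s)\ge c\,\omega(s)-Cd^{-1/2}.
\]
Integrating towards $s=0$, we get $\omega(s)\le Cd^{-1/2}$ for small $s$.

For $0<\epsilon<1$, we distinguish the cases $Y\le\epsilon(F^2+Y)$ and $Y>\epsilon(F^2+Y)$. This gives $\E Y^{p/4}\le C(\epsilon^{p/4}+d^{-1/2}/\epsilon)\Lambda^p$. Hence
\begin{equation}\label{lln}
\big\||H|_\op\big\|=o(\Lambda),\qquad \E|N-\beta F|^{p/2}=o(\Lambda^p).
\end{equation}
We apply the first relation at the scale $us$ and use \eqref{doubling}. It shows that we can take $\eta=o(1)$.

\subsubsection{The last cancellation}

Let $\tau=\sup_{|e|=1}|\partial_eT|$. We have $\partial_eG=He$, and $|\partial_eH|=|\nabla(He)|$ by symmetry. Lemma \ref{l:heat} gives $|\nabla(He)|^2\le2P_{1/2}|H_{1/2}|_\op^2$. Hence $\|\tau\|=o(\Lambda)$. Note also that $|\nabla|T||\le\tau$.

Below, $\approx$ denotes equality up to $o(\Lambda^p)$. We first remove the projections in \eqref{calE}. The resulting corrections are controlled by
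\begin{gather*}
\E_Z\frac{|HZ|^2}{|Z|^2}=\frac Nd,\qquad \E_Z\frac{(G\cdot Z)^2}{|Z|^2}=\frac Fd,\\
\E_Z\frac{|\nabla^2g[Z,Z]|^2}{|Z|^2}=\frac{|\Delta g|^2+2|\nabla^2g|^2}{d+2}\qquad(g=\vartheta_1\text{ or }G),
\end{gather*}
together with \eqref{zz}. They are at most $Cd^{-1/2}\Lambda^2$ in $L^{p/2}$.

Next, \eqref{lln} allows us to replace $w$ by $\tilde w=(|T|^2/(1+\beta))^{p/2-1}$. Indeed, $w-\tilde w$ is $o(\Lambda^{p-2})$ in $L^{p/(p-2)}$. Thus
\[
\E\,w\mathcal E\approx\E\,\tilde w\Big\{|\nabla H|^2-\langle H,\Delta H\rangle-(1+\beta)(N-G\cdot\Delta G)\Big\}.
\]
We integrate the two Laplacians by parts. The terms in which the derivative falls on $\tilde w$ are bounded by $C\,\E|T|^{p-2}\tau^2\approx0$. So
\begin{equation}\label{last}
\E\,w\mathcal E\approx2\,\E\,\tilde w\big\{|\nabla H|^2-(1+\beta)N\big\}.
\end{equation}

Finally, we apply Proposition \ref{p:lead} to $\Phi=|T|^p=(F+N)^{p/2}$. Here
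\[
B[\nabla T]=p|T|^{p-2}\big(N+|\nabla H|^2+(p-2)|\nabla|T||^2\big),
\]
and the last term is negligible. We obtain
\[
\E\,\tilde w\,(N+|\nabla H|^2)\approx\E\,\tilde w\,\big(\beta F+2\beta N+\beta(1-\beta)F\big)\approx(2+\beta)\,\E\,\tilde wN,
\]
where the second step uses \eqref{lln}. The right side of \eqref{last} is therefore $o(\Lambda^p)$. This completes the proof of Theorem \ref{t:fixed}. \qed

\section{Link with cascades and ``negative dimensions''}\label{s:link}

Theorem \ref{t:mixed} says that the increments scale like a log-normal cascade with intermittency coefficient $\xi/d$. A singularity of codimension $\chi>1$ is absent from a typical line. It has a negative dimension in Mandelbrot's sense \cite{Man}. As shown in \cite{BGHM} for cascades, such a singularity becomes visible when the number of samples grows as a power of the resolution.

For $r=2^{-j}$, let $\mathcal M_j$ be the largest absolute value among $\lceil r^{-\chi}\rceil$ independent copies of $\delta_r\theta$.

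\begin{theo}\label{t:sup}
{\bf Scaling of the supremum.}
For every $\xi\in(0,2)$ there are $c>0$, $d_0$ and $C$ with the following property. If $d\ge d_0$ and $1\le\chi\le cd$, then, almost surely,
\[
\limsup_{j\to\infty}\Big|\frac{\log_2\mathcal M_j}{-j}-\frac{2-\xi}{2}+\sqrt{\frac{2\xi\chi}{d}}\,\Big|
\le Cd^{-1/8}\sqrt{\frac\chi d}.
\]
\end{theo}

\begin{proof}
Put
\[
a=\xi/d,\qquad p=\sqrt{2\chi/a},\qquad \ell=\log(1/r),\qquad X=\log\big(r^{\beta-1}|\delta_r\theta|\big).
\]
Then $p\ge\sqrt d$, and $2p\le\alpha_0d$ if $c$ is small. By Theorem \ref{t:mixed}, for each $q\in[p/2,2p]$ and for large $j$,
\begin{equation}\label{mgf}
\Big|\ell^{-1}\log\E e^{qX}-\frac{aq^2}{2}\Big|\le C\chi d^{-1/4}.
\end{equation}
Let $\delta=C'd^{-1/8}$, with $C'$ large.

Markov's inequality with $q=p$ gives $\mathbb P(X\ge(1+\delta)ap\ell)\le r^{\chi(1+\delta)}$.

For the lower bound, take $q=(1-2\delta)p$, and tilt the law of $X$ by $e^{qX}$. We apply \eqref{mgf} at $q$ and at $q\pm\delta p$. Under the tilted law, this shows that $|X-aq\ell|\le\delta ap\ell$ with probability at least $1/2$. Therefore
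\[
\mathbb P\big(X\ge(1-3\delta)ap\ell\big)\ge\tfrac12e^{-\ell(\chi(1-\delta)^2+C\chi d^{-1/4})}\ge\tfrac12r^{\chi(1-\delta)}.
\]
Since $ap=\sqrt{2\xi\chi/d}$, the Borel--Cantelli lemma concludes the proof.
\end{proof}

\appendix

\section{Lemmas used for the proofs of Theorems \ref{t:mixed} and \ref{t:fixed}}

The constants in the first two lemmas are absolute.

\begin{lem}\label{l:heat}
Let $g$ be a stationary random field in $L^p$, $p\ge2$, with values in a Euclidean space. Then
\begin{equation}\label{mehler}
\sum_{n\ge0}\frac{u^n}{n!}|\nabla^nP_ug|^2=P_u|g|^2 .
\end{equation}
Consequently, $\|\nabla^nP_ug\|\le\sqrt{n!}\,u^{-n/2}\|g\|$. Moreover,
\[
\|\Delta P_ug\|\le2\sqrt p\,u^{-1}\|g\|,
\]
and $\|\operatorname{div}P_ug\|\le\sqrt{p/u}\,\|g\|$ if $g$ is $\R^d$-valued.
\end{lem}

\begin{proof}
Identity \eqref{mehler} is Parseval's formula for the Hermite expansion of $g(x+\sqrt uZ)$. Jensen's inequality gives the first bound.

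Let $p'$ be the conjugate exponent of $p$, and let $h$ be a scalar field. We have $\partial_eP_uh=u^{-1/2}\E_Z(Z\cdot e)h(\sqrt uZ)$ and $\|Z_1\|\le\sqrt p$. Hence
\[
|\nabla P_uh|\le\sqrt{p/u}\,(P_u|h|^{p'})^{1/p'}.
\]
Take $h=|y|^{p-2}y$, where $y=\operatorname{div}P_ug$. By stationarity,
\[
\|y\|^p=-\E\,\nabla P_uh\cdot g\le\sqrt{p/u}\,\|y\|^{p-1}\|g\| .
\]
This proves the bound on the divergence.

Writing $\Delta P_u=\operatorname{div}P_{u/2}\nabla P_{u/2}$ gives the bound on the Laplacian for scalar $g$. For vector-valued $g$, apply it to the scalar product of $g$ with an independent standard Gaussian vector.
\end{proof}

\begin{lem}\label{l:iso}
Let $2\le p\le d$.

(i) If $U$ is an isotropic random vector in $\R^n$, with $n\in\{d-1,d\}$, then $\|U\|\asymp\sqrt{d/p}\,\|U_1\|$ and
\[
(p-1)\,\E|U_1|^{p-2}|U|^2=(n+p-2)\,\E|U_1|^p .
\]

(ii) Let $M$ be a random symmetric $d\times d$ matrix whose law is invariant under orthogonal conjugation. Then
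\begin{gather*}
\|M_{11}\|\le2\|M_{12}\|+d^{-1}\|\tr M\|,\\
\|Me_1\|\le C\sqrt{d/p}\,\|M_{12}\|+d^{-1}\|\tr M\|,\qquad
\big\||M|_\op\big\|\le C\sqrt{d/p}\,\|Me_1\| .
\end{gather*}
\end{lem}

\begin{proof}
Let $\sigma$ be uniform on the unit sphere of $\R^n$. Then $\|\sigma_1\|\asymp\sqrt{p/d}$ and $\E|\sigma_1|^p/\E|\sigma_1|^{p-2}=(p-1)/(n+p-2)$. This gives (i).

For (ii), a rotation by $\pi/4$ shows that $M_{11}-M_{jj}$ has the law of $2M_{12}$ for $j\ne1$. Averaging over $j$ gives the first bound. The second follows by applying (i) to $(M_{i1})_{i\ne1}$. For the third, take $n=d$ and $\sigma$ independent of $M$. Then $\|Me_1\|=\|M\sigma\|$, and $|M\sigma|\ge|M|_\op|\sigma\cdot e|$, where $e$ is a top unit eigenvector of $M$.
\end{proof}

\begin{lem}\label{l:taylor}
Let $(g_u)$ have size $A$, and write $g=g_1$. Then
\begin{align*}
g^\ev&=g+O(v\sqrt p\,A), & g^\ev&=g-\tfrac v2\nabla^2g[Z,Z]+O(v^2pA),\\
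g^\od&=O(\sqrt v\,A), & g^\od&=\sqrt v\,\nabla g[Z]+O(v^{3/2}\sqrt p\,A).
\end{align*}
Suppose that $\||H_u|_\op\|\le Au^{-3}$ for $u\le1$, and that $\||\Delta H_u|_\op\|\le A'$ for $1/2\le u\le1$. Then, for every random unit vector $e$ independent of $Z$,
\[
H^\ev e=He+O(v(A+A')),\qquad H^\od e=O(\sqrt v\,A).
\]
All these remainders keep their order when multiplied by $Z\cdot e$, $Z_1Z_2$, $|Z|/\sqrt d$ or $|Z|^2/d$.
\end{lem}

\begin{proof}
The Hermite expansion of $g(i\sqrt vZ)$ is
\[
g(i\sqrt vZ)=\sum_{n\ge0}\frac{(i\sqrt v)^n}{n!}\,\nabla^ng_{1-v}\,[:\!Z^{\otimes n}\!:],
\]
where the colons denote Wick products. Indeed, the $n$-th coefficient is obtained by averaging the $n$-th derivative in $Z$, and $\E_Zg(i\sqrt vZ)=g_{1-v}$. The even terms form $g^\ev$, and the odd terms form $ig^\od$.

Let $\mathcal L$ be the operator that multiplies the $n$-th chaos by $1+n$. Let $\psi_j$ be the sum of the terms with $n\ge j$, for $j\le4$. We apply \eqref{mehler} with $u=1/2$ to the field $g_{1/2-v}$. This gives
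\[
\E_Z|\mathcal L\psi_j|^2\le\sup_{n\ge j}(1+n)^2(2v)^n\;P_{1/2}|g_{1/2-v}|^2
\le\frac{Cv^j}{(1-2v)^2}\,P_{1/2}|g_{1/2-v}|^2 .
\]
Hence $\mathcal L\psi_j=O(v^{j/2}A)$.

It remains to replace $g_{1-v}$ by $g$ in the first terms. Since $1-v\ge1/2$, Lemma \ref{l:heat} gives, for $n\le2$,
\[
\|\nabla^n(g_{1-v}-g)\|\le Cv\sqrt p\,A,\qquad
\big\|g_{1-v}-g+\tfrac v2\Delta g\big\|\le Cv^2pA .
\]
Together with $\nabla^2g[:\!Z\otimes Z\!:]=\nabla^2g[Z,Z]-\Delta g$, this proves the four expansions.

The bound on $\psi_j$ holds for each realization of the field. We may therefore apply it to $H_ue$ with $e$ frozen, and use $|H_ue|\le|H_u|_\op$. Also $\||H_{1-v}-H|_\op\|\le vA'/2$. This proves the two statements on $H$.

Finally, Gaussian integration by parts gives
\[
\E_Z(Z\cdot e)^2|\psi|^2\le2\,\E_Z|\psi|^2+4\,\E_Z|\partial_e\psi|^2 .
\]
Use this once or twice, and sum over a basis for the factors $|Z|$. Each of the four multipliers then sends $\psi$ to a function whose $L^2(Z)$ norm is at most $C$ times that of $\mathcal L\psi$. All the remainders above were bounded in this stronger norm.
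\end{proof}

\begin{thebibliography}{99}
\bibitem{BGHM} E. Bacry, A. Gloter, M. Hoffmann and J.-F. Muzy. Multifractal analysis in a mixed asymptotic framework. \emph{Ann. Appl. Probab.} 20 (2010), 1729--1760.
\bibitem{BL} E. Balkovsky and V. Lebedev. Instanton for the Kraichnan passive scalar problem. \emph{Phys. Rev. E} 58 (1998), 5776.
\bibitem{BGK} D. Bernard, K. Gaw\c{e}dzki and A. Kupiainen. Anomalous scaling in the $N$-point functions of a passive scalar. \emph{Phys. Rev. E} 54 (1996), 2564.
\bibitem{CF} M. Chertkov and G. Falkovich. Anomalous scaling exponents of a white-advected passive scalar. \emph{Phys. Rev. Lett.} 76 (1996), 2706.
\bibitem{CFKL} M. Chertkov, G. Falkovich, I. Kolokolov and V. Lebedev. Normal and anomalous scaling of the fourth-order correlation function of a randomly advected passive scalar. \emph{Phys. Rev. E} 52 (1995), 4924.
\bibitem{DGP} T. D. Drivas, L. Galeati and U. Pappalettera. Anomalous dissipation and regularization in isotropic Gaussian turbulence. arXiv:2509.10211.
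\bibitem{Ey} G. L. Eyink. Intermittency and anomalous scaling of passive scalars in any space dimension. \emph{Phys. Rev. E} 54 (1996), 1497.
\bibitem{FGV} G. Falkovich, K. Gaw\c{e}dzki and M. Vergassola. Particles and fields in fluid turbulence. \emph{Rev. Mod. Phys.} 73 (2001), 913--975.
\bibitem{GGM} L. Galeati, F. Grotto and M. Maurelli. Anomalous regularization in Kraichnan's passive scalar model. Preprint, 2024.
\bibitem{GK} K. Gaw\c{e}dzki and A. Kupiainen. Anomalous scaling of the passive scalar. \emph{Phys. Rev. Lett.} 75 (1995), 3834.
\bibitem{Hak} V. Hakulinen. Passive advection and the degenerate elliptic operators $M_n$. \emph{Comm. Math. Phys.} 235 (2003), 1--45.
\bibitem{K68} R. H. Kraichnan. Small-scale structure of a scalar field convected by turbulence. \emph{Phys. Fluids} 11 (1968), 945--953.
\bibitem{K94} R. H. Kraichnan. Anomalous scaling of a randomly advected passive scalar. \emph{Phys. Rev. Lett.} 72 (1994), 1016.
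\bibitem{LJR02} Y. Le Jan and O. Raimond. Integration of Brownian vector fields. \emph{Ann. Probab.} 30 (2002), 826--873.
\bibitem{LJR04} Y. Le Jan and O. Raimond. Flows, coalescence and noise. \emph{Ann. Probab.} 32 (2004), 1247--1315.
\bibitem{LCT} L. Li, A. L. P. Considera and S. Thalabard. Simulating passive scalar advection in rough Kraichnan flows. arXiv:2608.29321.
\bibitem{MT} A. A. Mailybaev and S. Thalabard. Perturbative anomalous exponents from Kolmogorov multipliers. arXiv:2605.26359.
\bibitem{Man} B. B. Mandelbrot. Negative fractal dimensions and multifractals. \emph{Physica A} 163 (1990), 306--315.
\end{thebibliography}

\end{document}
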